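\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathscr N}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bu}{\mathbf u}
\newcommand{\sz}{\mathsf z}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Whitham's Modulation Theory for 3D Water Waves]{A Justification of Whitham's Modulation Theory for 3D Water Waves of Finite Amplitude}
\author{Claude}
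\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider slowly modulated waves of finite steepness in the 3D irrotational gravity water wave problem on deep water. Whitham's theory predicts that such a wave resembles a Stokes wave near each point, with a wave vector and a wave action that obey a first order system. We prove this for analytic modulations, on the natural time scale and without assuming that the amplitude is small. The theorem covers localized packets built from the Stokes waves that precede the first degenerate one. It also covers periodic modulations of every wave on the Stokes branch outside a discrete set, so the waves may be arbitrarily close to stagnation. It includes the Benjamin--Feir regime, where Whitham's system is ill-posed. We construct an approximate solution with exponentially small residual, and control the remainder by an energy estimate whose growth rate does not depend on the size of the packet.
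\end{abstract}

\maketitle

\section{Introduction}

Consider a body of inviscid, incompressible, irrotational fluid that moves under gravity beneath a free surface. We take the depth to be infinite, neglect surface tension, and normalize the acceleration of gravity to $1$. If the surface is the graph $z=\eta(x,t)$ over $x\in\R^2$ and the velocity is $\nabla_{x,z}\phi$, the equations of motion are
\begin{equation}\label{WW}
\begin{aligned}
R_0&:=\Delta_{x,z}\phi=0 &&\text{in } z<\eta,\\
R_1&:=\eta_t-N\cdot\nabla_{x,z}\phi=0 &&\text{on } z=\eta,\\
R_2&:=\phi_t+\tfrac12|\nabla_{x,z}\phi|^2+\eta=0 &&\text{on } z=\eta,
\end{aligned}
\end{equation}
where $N=(-\nabla\eta,1)$ and the velocity vanishes at great depth. The state is determined by $\eta$ and $\psi=\phi|_{z=\eta}$.

Totz \cite{Totz} proved that a wave packet of length $\epsilon^{-1}$ and steepness $O(\epsilon)$ is governed by the hyperbolic cubic Schr\"odinger equation for times $O(\epsilon^{-2})$. The corresponding 2D results are in \cite{TW,DSW,IT}, and interacting packets in finite depth are treated in \cite{Gi}. All of these works expand about the flat surface, and the steepness has to vanish with $\epsilon$. Our goal is to justify the modulation approximation when the steepness is \emph{fixed}. The formal theory for that regime is due to Whitham \cite{Wh1,Wh2} and, for deep water, to Lighthill \cite{Li}. It replaces the sinusoidal carrier by an exact periodic wave, so we begin with these waves. Brackets $\av{\cdot}$ denote the mean over $\theta\in\R/2\pi\mathbb Z$.

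\begin{definition}
A \textbf{Stokes wave} $(h,f,c)$ is a smooth solution of \eqref{WW} of the form $\eta=h(\theta)$, $\phi=f(\theta,z-\eta)$, where $\theta=x_1-ct$ and $c>0$. We require that $h,f$ be $2\pi$-periodic in $\theta$, that $h$ be even with $\av{h\cos\theta}>0$, that $f(\theta,s)$ be odd in $\theta$ and decay as $s\to-\infty$, and that $\phi_{x_1}<c$ on the surface. Its \textbf{impulse} is $I=\av{h\,f_\theta|_{s=0}}$. This is positive, since $cI$ is twice the mean kinetic energy.

The wave is \textbf{nondegenerate} if every periodic solution $(\dot h,\dot f,\dot c)$ of the linearized steady equations, with $\dot f$ decaying and $\dot I=0$, is a multiple of $(h_\theta,f_\theta,0)$.

A \textbf{regular family} consists of an interval $\mathcal I$, relatively open in $[0,\infty)$, and a wave of impulse $I$ for each $I\in\mathcal I$, depending continuously on $I$ in $C^\infty$. For $I>0$ this is a nondegenerate Stokes wave, and for $I=0$ it is the flat state $(0,0,1)$.
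\end{definition}

By the \emph{Stokes branch} we mean the path of waves constructed in \cite{BDT,BT}, which starts at the flat state and along which the crest approaches stagnation. Nondegeneracy excludes very little of it.

\begin{proposition}\label{Branch}
The degenerate waves on the Stokes branch occur at a set of parameter values without finite accumulation point. Every nondegenerate wave belongs to a regular family. The flat state and all waves on the branch before the first degenerate one belong to a single regular family.
\end{proposition}

Fix a regular family. Let $\mathcal P$ be the set of $p=(k,Z)\in(\R^2\setminus\{0\})\times\mathbb C$ with $I:=|k|^{5/2}|Z|^2\in\mathcal I$. Rescaling the wave of impulse $I$ gives an exact solution with phase $\theta=k\cdot x-\omega^\circ t$:
\begin{equation}\label{Family}
H^\circ(\theta;p)=|k|^{-1}h(\theta+\arg Z),\quad
\varphi^\circ(\theta,s;p)=|k|^{-\frac32}f(\theta+\arg Z,|k|s),\quad
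\omega^\circ(p)=|k|^{\frac12}c .
\end{equation}
We write $v^\circ(\theta,s;p)$ for its velocity field. Its \textbf{wave action} is $A=\av{H^\circ\varphi^\circ_\theta|_{s=0}}=|Z|^2$, and its mean energy per unit area is denoted by $E(k,A)$. Whitham's prediction is that there are solutions of \eqref{WW} of the form
\[
\eta\approx H^\circ\big(S(X,T)/\epsilon;\ \nabla S(X,T),\,Z(X,T)\big),\qquad X=\epsilon x,\quad T=\epsilon t,
\]
in which $S$ and $A=|Z|^2$ solve
\begin{equation}\label{Whitham}
S_T+\partial_AE(\nabla S,A)=0,\qquad A_T+\nabla\cdot\nabla_kE(\nabla S,A)=0 .
\end{equation}
This Hamiltonian form of the equations is due to Hayes \cite{Ha2}. For small $A$, Stokes' expansion gives $E=|k|^{1/2}A+\frac12|k|^3A^2+O(A^3)$, and the first two terms turn \eqref{Whitham} into a dispersionless hyperbolic Schr\"odinger equation.

Whitham's theory has been justified for integrable equations, beginning with \cite{LL}. It has also been justified for Schr\"odinger equations, whose gauge symmetry reduces a wave train to a constant state \cite{Ge,Gr,DS,BKS,CG}, and for a semilinear wave equation \cite{Le}. We know of no justification for the water wave problem in either two or three dimensions. We carry one out in the following steps:
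\begin{itemize}
\item[(i)] The system \eqref{Whitham} is solved in a space of analytic functions.
\item[(ii)] An approximate solution of \eqref{WW} is constructed with residual $O(e^{-C/\epsilon})$.
\item[(iii)] Its distance to a true solution is shown to grow by at most $Ce^{C|t|}$, uniformly in $\epsilon$.
\item[(iv)] The true solution is continued to times of order $\epsilon^{-1}$.
\end{itemize}

There are three main difficulties. The first is that Stokes waves are unstable \cite{NS,BMV,CS}, at a rate that is now independent of $\epsilon$. Errors can be amplified by $e^{C/\epsilon}$, so an expansion of finite order is useless. We overcome this by making the residual exponentially small. This strategy was used for semilinear equations by G\'erard \cite{Ge} and Lebeau \cite{Le}, and our iteration on shrinking complex domains follows Neishtadt \cite{Ne}.

The second difficulty is particular to deep water. The packet drives a return flow whose potential obeys an equation of the form $(|D|+\epsilon\partial_T^2)\Psi=g$. Expanding the inverse of this operator in powers of $\epsilon$ costs two time derivatives at each order. That would give a residual no better than $e^{-C/\sqrt\epsilon}$, and on $\R^2$ the expansion is also singular at frequency zero. We instead invert the operator on a rhombus in the complex $T$-plane, with bounds that are uniform through the resonance (Lemma \ref{LongWave}).

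The third difficulty is that the amplitude of a packet tends to zero at infinity, where the phase loses its meaning. As in Grenier's work \cite{Gr}, we use the redundant pair of a real phase and a complex amplitude. The linear problem for the correctors is then uniformly solvable down to zero amplitude (Lemma \ref{RightInverse}).

We now state the main result. Let $\X$ be $\R^2$ or $\mathbb T^2=(\R/2\pi\mathbb Z)^2$, let $\X_\epsilon=\epsilon^{-1}\X$, and let $\mathcal S=\X_\epsilon\times(-\infty,0)$. We regard the velocity as a function on $\mathcal S$ by setting $v(x,s,t)=(\nabla_{x,z}\phi)(x,s+\eta,t)$. Call $p_0=(\nabla S_0,Z_0)$ \textbf{admissible} if it takes values in a compact subset of $\mathcal P$, if its four real components extend to bounded holomorphic functions on a tube $|\Im X|<\sigma_0$, and if one of the following holds.
\begin{itemize}
\item \emph{Packets}, $\X=\R^2$. For some $p_\infty=(k_\infty,0)$, the function $p_0-p_\infty$ is bounded in $L^1$ on the planes $\Im X=\mathrm{const}$ of the tube.
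\item \emph{Wave trains}, $\X=\mathbb T^2$. The function $p_0$ is periodic. Here we consider only those $\epsilon$ for which $e^{iS_0/\epsilon}$ is periodic, and we put $p_\infty=0$.
\end{itemize}

\begin{theorem}\label{Main}
Let a regular family, admissible data $(\nabla S_0,Z_0)$ and an integer $n\ge10$ be given. Then there are $\mathscr T,\gamma,\nu,C,\epsilon_0>0$ and an analytic solution $(S,A)$ of \eqref{Whitham} on $|T|\le\mathscr T$, with data $(S_0,|Z_0|^2)$, such that the following hold for $0<\epsilon\le\epsilon_0$ and $|t|\le\mathscr T\epsilon^{-1}$.
\begin{itemize}
\item[(a)] There is an approximate solution $(\eta_a,\phi_a)$ of \eqref{WW} whose residuals $R_0,R_1,R_2$ are at most $e^{-3\gamma/\epsilon}$ in $H^n$.
\item[(b)] For all data $(\eta_0,\psi_0)\in H^\infty(\X_\epsilon)$ within $e^{-3\gamma/\epsilon}$ of $(\eta_a,\psi_a)|_{t=0}$ in $H^{n+1}$, the solution of \eqref{WW} exists and is smooth on the whole time interval, and
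\[
\|\eta-\eta_a\|_{H^n(\X_\epsilon)}+\|v-v_a\|_{H^n(\mathcal S)}\le e^{-\gamma/\epsilon}.
\]
\item[(c)] There is a function $Z^\epsilon(X,T)$ with $|Z^\epsilon|^2=A$ and $Z^\epsilon|_{T=0}=Z_0$, each derivative of which is bounded uniformly in $\epsilon$, such that these solutions satisfy
\begin{align*}
\big|\eta-H^\circ(S/\epsilon;\nabla S,Z^\epsilon)\big|&\le C\epsilon,\\
\big|\nabla_{x,z}\phi-v^\circ(S/\epsilon,z-\eta;\nabla S,Z^\epsilon)-\nabla_{x,z}\big(e^{\epsilon z|D|}\Psi^0\big)\big|&\le C\big(\epsilon e^{\nu(z-\eta)}+\epsilon^2\big).
\end{align*}
Here $|D|=(-\Delta_X)^{1/2}$, $\Psi^0=|D|^{-1}\nabla_X\cdot(A\nabla_X S)$, and all slow functions are evaluated at $(\epsilon x,\epsilon t)$.
\end{itemize}
\end{theorem}

On the time interval of the theorem the wave vector and the amplitude change by amounts that are independent of $\epsilon$. Part (c) also identifies the return flow beneath a steep group, which for small waves is the mean flow in Dysthe's equation \cite{Dy}.

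\begin{remark}
For plane modulations, \eqref{Whitham} is elliptic when $E_{AA}E_{k_1k_1}<0$. This is Lighthill's instability criterion, and it holds for small $A>0$. Smooth solutions of analytic elliptic systems are analytic \cite{Mo}. So in this regime analyticity is no restriction: the theorem applies to \emph{every} smooth periodic plane solution of \eqref{Whitham}, near each interior point of its time interval.
\end{remark}

\begin{remark}
We do not claim that $\mathscr T$ exhausts the lifespan of the solution of \eqref{Whitham}, or that the tolerance in (b) can be made algebraic. In view of the instability one should expect neither. The theorem concerns a different regime from that of \cite{Totz} and does not contain it. For packets, the computations in \cite{LH} suggest that the first degenerate wave is the one of maximal impulse, with steepness about $0.43$, against $0.44$ for the highest wave. We make no use of these numbers.
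\end{remark}

The paper is organized as follows. Section 2 contains the two-scale form of the equations, the linear theory of Stokes waves and the analytic estimates. In Section 3 we derive \eqref{Whitham} and construct the approximate solution. Section 4 contains the energy estimate for the remainder, and Section 5 completes the proof of Theorem \ref{Main}. Proposition \ref{Branch} is proved in the appendix.

\section{The Governing Equations}

\subsection{Notation and the Two-Scale Equations}

In Sections 2 and 3, $\nabla$ is the gradient in $X$. We look for solutions of the form
\begin{equation}\label{Ansatz}
\eta=H(\theta,X,T),\qquad \phi=\varphi(\theta,z-\eta,X,T)+\Phi(X,\epsilon z,T),\qquad \theta=S(X,T)/\epsilon,
\end{equation}
where $\varphi(\theta,s,X,T)$ decays exponentially as $s\to-\infty$ and $\Phi(X,Y,T)=e^{Y|D|}\Psi(X,T)$. The function $\Psi$ will be analytic in $X$, so $\Phi$ is harmonic up to a positive height $Y$. Put $k=\nabla S$, $\omega=-S_T$ and
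\[
\D=k\partial_\theta+\epsilon\nabla,\qquad \D_t=-\omega\partial_\theta+\epsilon\partial_T,\qquad u=\D\varphi-\varphi_s\D H,\qquad \varphi^\flat=\varphi_\theta-H_\theta\varphi_s .
\]
The residual $R=(R_0,R_1,R_2)$ of \eqref{Ansatz} is then
\begin{equation}\label{Res}
\begin{aligned}
R_0&=\D\cdot u+\partial_s(\varphi_s-u\cdot\D H),\\
R_1&=\D_tH+(u+\epsilon\nabla\Phi)\cdot\D H-\varphi_s-\epsilon\Phi_Y,\\
R_2&=\D_t\varphi-\varphi_s\D_tH+\epsilon\Phi_T+\tfrac12|u+\epsilon\nabla\Phi|^2+\tfrac12(\varphi_s+\epsilon\Phi_Y)^2+H,
\end{aligned}
\end{equation}
with $s=0$ and $Y=\epsilon H$ in the last two lines. We use these formulas to define $R$ for arbitrary functions $k,\omega$. Setting $\epsilon=0$ gives a polynomial map $F(U;k,\omega)$ of $U=(H,\varphi)$, whose zeros are the steady waves.

Fix $m=n+6$ and $0<\nu<\min(1,\inf|\nabla S_0|)$, and restrict $\mathcal P$ to $|k|>\nu$. Let $\mathcal C^j$ be the H\"older space $C^{j,1/2}$ of periodic functions of $\theta$. Let $\mathcal C^j_\nu$ consist of the functions $g(\theta,s)$, $s\le0$, with $e^{-\nu s}g\in C^{j,1/2}$. Then $F$ maps
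\[
\mathbf E=\mathcal C^m\times\mathcal C^m_\nu\quad\text{into}\quad \mathbf F=\mathcal C^{m-2}_\nu\times\mathcal C^{m-1}\times\mathcal C^{m-1}.
\]
Two functionals on $\mathbf F$ express the conservation of mass and of wave action. With integrals in $s$ taken over $(-\infty,0)$, they are
\[
\fm(g)=\Big\langle g_1+\int g_0\,ds\Big\rangle,\qquad
\fw_U(g)=\Big\langle g_1\varphi^\flat|_{s=0}-g_2H_\theta+\int g_0\varphi^\flat\,ds\Big\rangle .
\]

\begin{lemma}\label{Conservation}
\begin{itemize}
\item[(a)] If $\Psi=0$, then $\fm(R)=\epsilon\partial_T\av H+\epsilon\nabla\cdot\av{\int u\,ds}$.
\item[(b)] If $k=\nabla S$ and $\omega=-S_T$, then
\[
\fw_U(R)=\epsilon\partial_T\av{H\psi_\theta}+\epsilon\nabla\cdot\Big\langle\int\varphi^\flat(u+\epsilon\nabla\Phi)\,ds\Big\rangle .
\]
\end{itemize}
In particular, $\fm(F(U;k,\omega))=\fw_U(F(U;k,\omega))=0$ for every $U$.
\end{lemma}

\begin{proof}
For (a), average the identity $R_1+\int R_0\,ds=\D_tH+\D\cdot\int u\,ds$. For (b) we follow Hayes \cite{Ha1} and replace $\theta$ in \eqref{Ansatz} by $S/\epsilon+\vartheta$, with $\vartheta$ a parameter. Then $\phi_\vartheta=\varphi^\flat$, and $\eta_t\phi_\vartheta-\phi_t\eta_\vartheta=\eta_t\psi_\vartheta-\psi_t\eta_\vartheta$ on the surface. Integrating the divergence of $\phi_\vartheta\nabla_{x,z}\phi$ in $z$ gives
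\[
R_1\phi_\vartheta-R_2\eta_\vartheta+\int_{-\infty}^\eta R_0\phi_\vartheta\,dz
=\eta_t\psi_\vartheta-\psi_t\eta_\vartheta+\nabla_x\cdot\int_{-\infty}^\eta\phi_\vartheta\nabla_x\phi\,dz
-\frac12\partial_\vartheta\Big(\eta^2+\int_{-\infty}^\eta|\nabla_{x,z}\phi|^2dz\Big).
\]
Now average over $\vartheta$.
\end{proof}

\subsection{The Linearization about a Stokes Wave}

Write $U^\circ=(H^\circ,\varphi^\circ)$, and let $L(p)$ and $F_\omega(p)$ be the derivatives of $F$ in $U$ and in $\omega$ at $(U^\circ;k,\omega^\circ)$. Thus $F_\omega=-(0,H^\circ_\theta,\varphi^{\circ\flat}|_{s=0})$. By Lemma \ref{Conservation}, $\fm$ and $\fw_{U^\circ}$ annihilate $F_\omega$ and the range of $L$.

The Taylor coefficient of a flow is $\fa=-\partial_z(\text{pressure})$ on the surface. It is positive for each wave \eqref{Family} by Hopf's lemma, since the pressure is superharmonic, vanishes on the surface and grows with depth.

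\begin{lemma}\label{Index}
At a rescaled Stokes wave, and at the flat state, $L:\mathbf E\to\mathbf F$ is a Fredholm operator of index $-1$. The elements of its kernel are smooth.
\end{lemma}

\begin{proof}
Given $(\dot H,\dot\varphi)\in\mathbf E$, regard $g=\dot\varphi-\varphi^\circ_s\dot H$ as a function on the fluid domain of the wave. With $b=k\cdot u|_{s=0}-\omega<0$ we have
\[
L(\dot H,\dot\varphi)=\big(\Delta g,\ \ \partial_\theta(b\dot H)-N\cdot\nabla_{x,z}g,\ \ b\,\partial_\theta(g|_{s=0})+\fa\dot H\big).
\]
The term $\fa\dot H$ is compact, and without it the operator is triangular. The Dirichlet problem with source in $\mathcal C^{m-2}_\nu$ has a unique bounded solution. Expansion in Fourier series below the trough, together with Schauder estimates and $\nu<|k|$, shows that this solution is a constant plus an element of $\mathcal C^m_\nu$. Hence $g\mapsto(\Delta g,g|_{s=0})$ has index $-1$. The operators $b\partial_\theta$ and $\partial_\theta b$ have index $0$. This gives the index, and regularity follows by applying the third, first and second equations in turn.
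\end{proof}

\begin{lemma}\label{Analytic}
The map $p\mapsto(U^\circ,\omega^\circ)\in\mathbf E\times\R$ is real analytic on $\mathcal P\subset\R^4$. Moreover
\begin{equation}\label{Means}
\av{H^\circ}=0,\qquad k\Big\langle\int\varphi^{\circ\flat}ds\Big\rangle=kA,\qquad
\partial_AE=\omega^\circ,\qquad \nabla_kE=k\Big\langle\int(\varphi^{\circ\flat})^2ds\Big\rangle .
\end{equation}
\end{lemma}

\begin{proof}
Near a point with $Z\ne0$, consider the following system for $(U,\omega,\mu_1,\mu_2)$:
\begin{equation}\label{IFT}
F(U;k,\omega)=(0,\mu_1,\mu_2H_\theta),\qquad \av{H\varphi_\theta|_{s=0}}=|Z|^2,\qquad \Im\big(\bar Z\av{He^{-i\theta}}\big)=0 .
\end{equation}
Applying $\fm$ and then $\fw_U$ shows that $\mu_1=\mu_2=0$ for every solution. The same argument shows that $\dot\mu_1=\dot\mu_2=0$ in the kernel of the linearized system. By nondegeneracy that kernel contains only translations, and the last equation excludes them. The index is $-1+3-2=0$. So the analytic implicit function theorem applies, and by local uniqueness its solution is \eqref{Family}.

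Near $Z=0$ we solve instead
\[
F(U;k,\omega)=\big(0,\mu_1,\Re(\mu e^{i\theta})\big),\qquad \av{He^{-i\theta}}=\zeta
\]
for $(U,\mu_1,\mu)\in\mathbf E\times\R\times\mathbb C$. At $U=0$ and $\omega^2=|k|$ the linearized system has index $0$, and Fourier series show that it is injective. The solution is therefore analytic in $(\zeta,\bar\zeta,k,\omega)$, and again $\mu_1=0$. The system is equivariant under translations in $\theta$ and under the reflection $(H,\varphi)(\theta)\mapsto(H,-\varphi)(-\theta)$. Hence $\mu=\zeta\,G(|\zeta|^2,k,\omega)$ with $G$ real and analytic, and $G(0,k,\omega)=2(1-\omega^2/|k|)$. Solving $G=0$ gives $\omega$ as an analytic function of $(|\zeta|^2,k)$. The action of the resulting wave is an analytic function of the same variables, and equals $2|k|^{-1/2}|\zeta|^2+O(|\zeta|^4)$. So $\zeta\mapsto Z$ is an analytic change of variables.

We turn to \eqref{Means}. By Bernoulli's equation and the kinematic condition, $\av{H^\circ}$ is the mean flux through the surface of the field $v_3v-\frac12|v|^2e_3$. This field is divergence free and decays, so the flux vanishes. The second identity is an integration by parts in $\theta$. Finally, in the variables $(\theta,z)$,
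\[
E=\frac12\Big\langle H^2+\int_{-\infty}^H(|k|^2\phi_\theta^2+\phi_z^2)\,dz\Big\rangle .
\]
Vary the wave within the family, and use Green's formula together with $H+\frac12|v|^2=\omega\phi_\theta$ and $N\cdot v=-\omega H_\theta$ on the surface. The result is
\[
\dot E=\dot k\cdot k\Big\langle\int\phi_\theta^2\,dz\Big\rangle+\omega\av{\psi_\theta\dot H-H_\theta\dot\psi}.
\]
The last bracket is $\dot A$.
\end{proof}

For $\dot p\in\R^4$ let $(\dot H,\dot\varphi)=\partial_pU^\circ\,\dot p$, and define
\[
M(p)\dot p=\big(0,\ \dot H,\ (\dot\varphi-\varphi_s^\circ\dot H)|_{s=0}\big).
\]
We write $M\dot p=M_k\dot k+M_Z\dot Z$. Directly from the definitions and \eqref{Means},
\begin{equation}\label{Mprop}
\fm(M\dot p)=0,\qquad \fw_{U^\circ}(M_Z\dot Z)=2\Re(\bar Z\dot Z),\qquad M_Z(iZ)=-F_\omega .
\end{equation}

\begin{lemma}\label{RightInverse}
For every $p\in\mathcal P$ the operator $(U,\dot Z)\mapsto L(p)U+M_Z(p)\dot Z$ maps $\mathbf E\times\R^2$ onto $\ker\fm$. It has a right inverse $\mathsf R(p)$ that depends analytically on $p$.
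\end{lemma}

\begin{proof}
The operator has index $1$ as a map into $\mathbf F$, and its range lies in $\ker\fm$. For surjectivity it is therefore enough to show that its kernel has dimension at most two. Let $(U,\dot Z)$ be in the kernel.

If $Z\ne0$, applying $\fw_{U^\circ}$ gives $\dot Z=i\beta Z$ with $\beta$ real. By \eqref{Mprop}, $LU-\beta F_\omega=0$, so $(U,-\beta)$ solves the linearized steady equations. By nondegeneracy, the one condition $\dot I=0$ reduces the space of such solutions to a line.

If $Z=0$, we use Fourier series. Only the modes $e^{\pm i\theta}$ can occur, because $j^2\omega^2\ne|j||k|$ for $|j|\ge2$ and $\varphi$ decays. Let $H_1,\psi_1$ be the first Fourier coefficients of $H$ and $\varphi|_{s=0}$, and put $\dot\zeta=(\omega/2)^{1/2}\dot Z$. The equations are
\[
-i\omega H_1-\omega^2\psi_1+\dot\zeta=0,\qquad -i\omega\psi_1+H_1+(i\omega)^{-1}\dot\zeta=0 .
\]
They force $\dot\zeta=0$ and $H_1=i\omega\psi_1$, which leaves two real dimensions.

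Locally in $p$, fixing a complement of the kernel gives an analytic right inverse and an analytic basis of the kernel. Projecting orthogonally to the kernel in $L^2\times\R^2$ removes the dependence on the complement, and so defines $\mathsf R(p)$ on all of $\mathcal P$.
\end{proof}

\subsection{Analytic Estimates}

Let $\sigma,T_0,r\in(0,1]$. For complex $T$ put $|T|_1=|\Re T|+|\Im T|$, and let $D_r$ be the rhombus $|T|_1<rT_0$. For a complex Banach space $B$, let $\A_r(B)$ consist of the functions
\[
g=\int g_\xi(T)e^{i\xi\cdot X}d\xi,
\]
with $g_\xi:D_r\to B$ holomorphic, for which the norm
\[
\|g\|_r=\Big\|\sup_{T\in D_r}e^{\sigma(r-|T|_1/T_0)|\xi|}\,\|g_\xi(T)\|_B\Big\|_{L^1(d\xi)\cap L^2(d\xi)}
\]
is finite. Here $d\xi$ is Lebesgue measure if $\X=\R^2$ and counting measure on $\mathbb Z^2$ if $\X=\mathbb T^2$. We write $\A_r^+$ for this space with the constants adjoined.

All real spaces above are now complexified. In particular the two real components of $Z$ are complexified separately, and $|Z|^2$ means the sum of their squares. All of our constructions preserve the class of functions that are real for real $(X,T)$.

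\begin{lemma}\label{Algebra}
\begin{itemize}
\item[(a)] Bounded multilinear maps and bounded Fourier multipliers act on the spaces $\A_r$, with norms independent of $r$ and $T_0$. Also $\A_r^+\cdot\A_r\subset\A_r$.
\item[(b)] $\|\int_0^Tg\|_r\le T_0\|g\|_r$ and $\||D|\int_0^Tg\|_r\le\sigma^{-1}T_0\|g\|_r$.
\item[(c)] If $r'<r$, then
\[
\||D|^jg\|_{r'}\le \frac{j!}{(\sigma(r-r'))^{j}}\|g\|_r,\qquad \|\partial_Tg\|_{r'}\le \frac{2}{T_0(r-r')}\|g\|_r .
\]
\item[(d)] Let $G$ be a real analytic Banach space valued function on $\mathcal P$. If $\sigma$ and $\rho$ are small enough, then $g\mapsto G(p_0+g)$ is holomorphic from the ball $\|g\|_r<\rho$ into $\A_r^+$, with a bound independent of $r$ and $T_0$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is Young's inequality, since the weight is submultiplicative in $\xi$. For (b), integrate along the ray from $0$ to $T$ and use
\[
|\xi||T|\int_0^1e^{-\sigma|\xi|(1-\tau)|T|_1/T_0}\,d\tau\le T_0/\sigma .
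\]
The first bound in (c) follows from $y^j\le j!e^y$. For the second, apply Cauchy's formula on the circle of radius $(r-r')T_0/2$ about $T\in D_{r'}$. On this circle the weight for $r$ dominates the weight for $r'$ at $T$.

For (d), $G$ extends to a bounded holomorphic function on a complex neighborhood of the closure of $p_0(\R^2)$. If $\sigma$ and $\rho$ are small, then for $y\in\mathbb C^4$ with $\max|y_j|\le2\rho$ the function $G(p_0+y)$ is holomorphic and bounded on $|\Im X|\le2\sigma$. For packets it differs from $G(p_\infty+y)$ by $O(|p_0-p_\infty|)$. A shift of contour bounds the Fourier transform of its nonconstant part by $Ce^{-2\sigma|\xi|}$. Cauchy's formula in $y$ now bounds $\partial^\alpha G(p_0)/\alpha!$ in $\A_r^+$ by $C(2\rho)^{-|\alpha|}$, and we sum the Taylor series using (a).
\end{proof}

We fix $\sigma$ so that (d) applies to $U^\circ$, $\omega^\circ$, $\mathsf R$ and their first two derivatives, and so that $p_0-p_\infty$ and $\nabla p_0$ lie in $\A_1$.

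It remains to invert the long wave operator. Let $\Pi$ be the projection onto the frequencies with $\epsilon|\xi|\le(T_0/4\sigma)^2$, and define
\[
\mathcal K=|D|+\epsilon\partial_T^2\Pi,\qquad
\|\Psi\|_{\mathcal Y_r}=\||D|\Psi\|_r+\epsilon\sum_{j=0}^2\|\partial_T^j\Pi\Psi\|_r .
\]

\begin{lemma}\label{LongWave}
The operator $\mathcal K:\mathcal Y_r\to\A_r(\mathbb C)$ has a right inverse whose norm is bounded by an absolute constant.
\end{lemma}

\begin{proof}
We solve $\mathcal K\Psi=g$ one frequency at a time. Outside the range of $\Pi$, take $\Psi_\xi=g_\xi/|\xi|$. Inside it, put $\Omega=(|\xi|/\epsilon)^{1/2}$. If $\Omega\le1$, take
\[
\epsilon\Psi_\xi(T)=\int_0^T\frac{\sin\Omega(T-T')}{\Omega}\,g_\xi(T')\,dT' .
\]
The required bounds hold because $|T|\le1$ and the weight decreases along rays.

If $\Omega>1$, we integrate along segments from the top and bottom vertices of the rhombus:
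\[
Y_\pm(T)=\pm i\Omega\int_{\pm irT_0}^Te^{\mp i\Omega(T-T')}g_\xi(T')\,dT' .
\]
Then $Y_\pm'=\pm i\Omega(g_\xi-Y_\pm)$, and $\Psi_\xi=(Y_++Y_-)/(2|\xi|)$ is a solution. On the segment from $T$ to $irT_0$, the quantity $y=\Im(T'-T)$ is nonnegative, $|dT'|\le\sqrt2\,dy$ and $|T'|_1\le|T|_1+2y$. The weighted supremum of $Y_+$ is therefore at most that of $g_\xi$ multiplied by
\[
\sqrt2\,\Omega\int_0^\infty e^{-(\Omega-2\sigma|\xi|/T_0)y}\,dy\le2\sqrt2 .
\]
Here we used $2\sigma|\xi|/T_0\le\Omega/2$, which is the condition defining $\Pi$. The bound for $Y_-$ is the same. We conclude from
\[
\epsilon\Psi_\xi=\frac{Y_++Y_-}{2\Omega^2},\qquad \epsilon\Psi_\xi'=\frac{i(Y_--Y_+)}{2\Omega},\qquad \epsilon\Psi_\xi''=g_\xi-|\xi|\Psi_\xi .\qedhere
\]
\end{proof}

\section{The Calculation of the Approximate Solution}

\subsection{The Multiscale Expansion}

Our unknown is $\bu=(U^1,p_T,\Psi)$, where $U^1=(H^1,\varphi^1)$. It determines $p=(k,Z)=p_0+\int_0^Tp_T$, and in \eqref{Res} we set
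\begin{equation}\label{Profiles}
H=H^\circ(p)+\epsilon H^1-\epsilon\Psi_T,\qquad \varphi=\varphi^\circ(p)+\epsilon\varphi^1,\qquad \omega=\omega^\circ(p).
\end{equation}
The last term of $H$ is the change of mean level caused by the return flow. It cancels the leading part of $\epsilon\Phi_T$ in $R_2$. We wish to solve
\[
\F(\bu):=\big(\epsilon^{-1}R,\ \ k_T+\nabla\omega^\circ(p)\big)=0 .
\]
Since $F(U^\circ;k,\omega^\circ)=0$, substitution of \eqref{Profiles} into \eqref{Res} gives
\begin{equation}\label{Expansion}
\epsilon^{-1}R=LU^1+Mp_T+Q\nabla p-(k\cdot\nabla\Psi)F_\omega-(\mathcal K\Psi)\,\mathbf e+\mathcal E .
\end{equation}
Here $\mathbf e=(0,1,-\varphi^\circ_s|_{s=0})$, and $Q(p)\nabla p$ collects the terms in which exactly one $\nabla$ falls on $k$ or on $U^\circ(p)$. The coefficients $L,M,Q,F_\omega,\mathbf e$ are analytic functions of $p$, and $\mathcal E$ is the remainder. Lemma \ref{Conservation}(a), \eqref{Means} and \eqref{Mprop} give
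\begin{equation}\label{Mass}
\fm\circ L=0,\quad \fm\circ M=0,\quad \fm(F_\omega)=0,\quad \fm(\mathbf e)=1,\quad \fm(Q\nabla p)=\nabla\cdot(k|Z|^2).
\end{equation}

We write $\F=\F_0+(\mathcal E,0)$, and work in the spaces
\[
\mathcal X_r=\A_r(\mathbf E)\times\A_r(\mathbb C^4)\times\mathcal Y_r,\qquad \mathcal Z_r=\A_r(\mathbf F)\times\A_r(\mathbb C^2).
\]
By Lemma \ref{Algebra}(b), with $C$ independent of $T_0$,
\begin{equation}\label{Small}
\|p-p_0\|_r+\|\nabla(p-p_0)\|_r\le CT_0\|p_T\|_r .
\end{equation}
Consequently, on any given ball of $\mathcal X_r$ and for $T_0$ small enough, $\F_0$ is a holomorphic map into $\mathcal Z_r$. It is bounded uniformly in $r$, $T_0$ and $\epsilon$.

\begin{lemma}\label{Remainder}
Fix such a ball and such a $T_0$. If $r'<r$ and $\kappa=\epsilon/(r-r')$ is small enough, then $\mathcal E$ is holomorphic from the ball into $\A_{r'}(\mathbf F)$, and $\|\mathcal E\|_{r'}\le C\kappa$.
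\end{lemma}

\begin{proof}
On the ball, the quantities
\begin{equation}\label{List}
U^1,\quad p_T,\quad\nabla p,\quad\nabla\Psi,\quad|D|\Psi,\quad\epsilon\Pi\Psi_T,\quad\epsilon\Pi\Psi_{TT}
\end{equation}
are bounded in $\A_r$. By Lemma \ref{Algebra}(c), each application of $\epsilon\nabla$, $\epsilon|D|$ or $\epsilon\partial_T$ to one of them gains a factor $C\kappa$ in $\A_{r'}$. The multiplier $|D|^{-1}(1-\Pi)$ has norm $O(\epsilon)$. Hence $\epsilon(1-\Pi)\Psi_T$ and $\epsilon(1-\Pi)\Psi_{TT}$ are $O(\kappa)$, and $H$ is bounded in $\A_{r'}^+(\mathcal C^m)$.

The function $\Phi$ enters \eqref{Res} only through its first derivatives at $Y=\epsilon H$. For $\partial=\nabla$, $|D|$ or $\partial_T$ we have
\[
(\partial\Phi)|_{Y=\epsilon H}-\partial\Psi=\sum_{j\ge1}\frac{H^j}{j!}(\epsilon|D|)^{j-1}(\epsilon\partial)|D|\Psi .
\]
By Lemma \ref{Algebra}(c) the $j$th term is at most $(C\kappa)^j$, so the sum is $O(\kappa)$.

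Every other term of $\mathcal E$ is a product of analytic functions of $p$, of quantities in \eqref{List}, and of their derivatives. Inspection of \eqref{Res} shows that each such derivative comes with a factor $\epsilon$. For example, the last term of $H$ contributes $-(\epsilon\partial_T)\nabla\Psi$ to $\epsilon^{-1}\D H$. The terms with no such derivative and no additional factor $\epsilon\le\kappa$ are exactly those displayed in \eqref{Expansion}. Every term contains at least one factor from $\A_{r'}$, so Lemma \ref{Algebra}(a) completes the proof.
\end{proof}

\subsection{The Limit System and Whitham's Equations}

We first solve $\F_0=0$ with $\mathcal K$ replaced by $|D|$. In view of \eqref{Mass}, it suffices to solve
\begin{equation}\label{Limit}
\begin{aligned}
\Psi&=|D|^{-1}\nabla\cdot(k|Z|^2),\qquad k_T=-\nabla\omega^\circ(p),\\
(U^1,Z_T)&=-\mathsf R(p)\big[M_kk_T+Q\nabla p-(k\cdot\nabla\Psi)F_\omega-(|D|\Psi)\,\mathbf e\big].
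\end{aligned}
\end{equation}
The bracket lies in $\ker\fm$ because of the first equation. The functions $\nabla\Psi$ and $|D|\Psi$ are obtained from $\nabla(k|Z|^2)$ by bounded multipliers. So \eqref{Limit} expresses $p_T$ as a Lipschitz function of $p-p_0$ and $\nabla(p-p_0)$ in $\A_1$. By \eqref{Small}, the contraction principle gives a solution for all small $T_0$. We denote it by $\bu^0=(U^{1,0},p^0_T,\Psi^0)$. The quantities $U^{1,0}$, $p^0_T$, $\Psi^0$ and $|D|\Psi^0$ are bounded in $\A_1$ independently of $T_0$.

For fixed $T_0$ we have $\epsilon\partial_T^j\Psi^0=O(\epsilon)$ in $\A_{7/8}$ for $j\le2$. Thus $\bu^0$ is bounded in $\mathcal X_{7/8}$, independently of $T_0$ once $\epsilon$ is small. Lemma \ref{Remainder} then gives
\begin{equation}\label{Start}
\|\F(\bu^0)\|_{3/4}\le C\epsilon .
\end{equation}

Put $S=S_0-\int_0^T\omega^\circ(p^0)$ and $A=|Z^0|^2$, where $p^0=(k^0,Z^0)$. Then $\nabla S=k^0$, and the first equation of \eqref{Whitham} holds by \eqref{Means}. Apply Lemma \ref{Conservation}(b) to the profiles given by $\bu^0$. The left side is $O(\epsilon^2)$ by \eqref{Start}. By \eqref{Means}, the right side is
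\[
\epsilon\big(A_T+\nabla\cdot\nabla_kE(\nabla S,A)\big)+O(\epsilon^2).
\]
Since $S$ and $A$ do not depend on $\epsilon$, they solve \eqref{Whitham}. The function $\Psi^0$ is the one in Theorem \ref{Main}.

\subsection{Correction to Exponential Accuracy}

\begin{proposition}\label{Approx}
There are $T_0$, $K$ and $C$ such that for all small $\epsilon$ there is a real $\bu\in\mathcal X_{1/2}$ with
\[
\|\bu-\bu^0\|_{1/2}\le C\epsilon,\qquad \|\F(\bu)\|_{1/2}\le C\,2^{-1/(4K\epsilon)} .
\]
\end{proposition}

\begin{proof}
Let $\mathcal L=D\F_0(\bu^0)$. We first find a right inverse of $\mathcal L$ that loses no analyticity. Let $\mathcal L'$ be the part of $\mathcal L$ in which $p$ and $\nabla p$ are not varied:
\[
\mathcal L'(\dot U,\dot p_T,\dot\Psi)=\big(L\dot U+M\dot p_T-(k^0\cdot\nabla\dot\Psi)F_\omega-(\mathcal K\dot\Psi)\mathbf e,\ \ \dot k_T\big),
\]
with coefficients evaluated at $p^0$. To solve $\mathcal L'(\dot U,\dot p_T,\dot\Psi)=(g,g')$, put $\dot k_T=g'$, solve $\mathcal K\dot\Psi=-\fm(g)$ by Lemma \ref{LongWave}, and set
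\[
(\dot U,\dot Z_T)=\mathsf R(p^0)\big[g-M_kg'+(k^0\cdot\nabla\dot\Psi)F_\omega+(\mathcal K\dot\Psi)\mathbf e\big].
\]
The bracket lies in $\ker\fm$ by \eqref{Mass}. This right inverse is bounded independently of $T_0$, $\epsilon$ and $r\le7/8$. By \eqref{Small}, $\mathcal L-\mathcal L'$ has norm $O(T_0)$. We now fix $T_0$ so small that a Neumann series gives right inverses $\mathcal G_r:\mathcal Z_r\to\mathcal X_r$ of $\mathcal L$, bounded uniformly in $r$ and $\epsilon$.

Let $r_j=\frac34-jK\epsilon$, and define
\[
\bu^{j+1}=\bu^j-\mathcal G_{r_j}\F(\bu^j)\in\mathcal X_{r_j},\qquad 0\le j<J:=\lfloor1/(4K\epsilon)\rfloor .
\]
Write $d_j=\|\F(\bu^j)\|_{r_j}$, and suppose that $d_i\le2^{-i}d_0$ for $i\le j$. By \eqref{Start}, both $\bu^j$ and $\bu^{j+1}$ are within $C\epsilon$ of $\bu^0$ in $\mathcal X_{r_j}$. Since $\mathcal L(\bu^{j+1}-\bu^j)=-\F(\bu^j)$,
\[
\F(\bu^{j+1})=\big[\F_0(\bu^{j+1})-\F_0(\bu^j)-\mathcal L(\bu^{j+1}-\bu^j)\big]+\big(\mathcal E(\bu^{j+1})-\mathcal E(\bu^j),\,0\big).
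\]
Both $\F_0$ and $\mathcal E$ are holomorphic on the unit ball about $\bu^0$, so Cauchy's inequalities bound their derivatives near $\bu^0$. The first bracket is therefore at most $C\epsilon d_j$ in $\mathcal Z_{r_j}$. By Lemma \ref{Remainder} with $\kappa=1/K$, the second term is at most $CK^{-1}d_j$ in $\mathcal Z_{r_{j+1}}$. The constants do not depend on $j$ or $K$. Choosing $K$ large and then $\epsilon$ small gives $d_{j+1}\le d_j/2$. We take $\bu=\bu^J$.
\end{proof}

\section{The Remainder and Its Estimates}

The approximate solution is not small, and its Sobolev norms grow like $\epsilon^{-1}$. We therefore need a stability estimate whose constants involve only pointwise bounds in $x$. We prove it for Euler's equations in the coordinates $(x,s)$, where $s=z-\eta$, using Alinhac's good unknown \cite{Al} in the manner of \cite{MR}.

In this section $\nabla$ is the gradient in $(x,s)$. Put $\partial_0=\partial_t$, and let
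\[
\partial_j^\eta=\partial_j-(\partial_j\eta)\partial_s\quad(j=0,1,2),\qquad \partial_3^\eta=\partial_s,\qquad \nabla^\eta=(\partial_1^\eta,\partial_2^\eta,\partial_3^\eta).
\]
These operators commute. With $q=-\phi_t-\frac12|\nabla_{x,z}\phi|^2$, a solution of \eqref{WW} satisfies
\begin{align}
\partial_0^\eta v+v\cdot\nabla^\eta v+\nabla^\eta q=0,\quad \nabla^\eta\times v=0\ \text{ in }\mathcal S,&\qquad \eta_t=v\cdot N\ \text{ on }s=0,\label{E1}\\
\nabla^\eta\cdot v=0\ \text{ in }\mathcal S,&\qquad q=\eta\ \text{ on }s=0 .\label{E2}
\end{align}
Its Taylor coefficient is $\fa=1-q_s|_{s=0}$.

\begin{proposition}\label{Stability}
Suppose that $(\tilde\eta,\tilde v,\tilde q)$ has the following properties on a time interval containing $0$.
\begin{itemize}
\item[(i)] The derivatives in $(t,x,s)$ of order at most $n+2$ of $\tilde\eta$, $\tilde v$ and $\nabla\tilde q$ are square integrable, and are bounded by $\Lambda$ in $L^\infty$. Those of $\tilde v$ and $\nabla\tilde q$ are also bounded by $\Lambda$ in $L^2_sL^\infty_x$.
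\item[(ii)] $1-\tilde q_s\ge1/\Lambda$ on $s=0$.
\item[(iii)] The equations \eqref{E2} hold exactly. The equations \eqref{E1} hold up to errors which, together with their time derivatives, are at most $\varrho$ in $H^n$.
\end{itemize}
For a smooth solution of \eqref{WW} with $(\eta,\psi)\in H^\infty$, put
\[
\N(t)=\|\eta-\tilde\eta\|_{H^n}+\|v-\tilde v\|_{H^n}+\varrho .
\]
Then there is a constant $C_1$, depending only on $n$ and $\Lambda$, such that $\N(t)\le C_1e^{C_1|t|}\N(0)$ and $\fa\ge1/(2\Lambda)$ for as long as $\N\le1/C_1$.
\end{proposition}

\begin{proof}
Put $\zeta=\eta-\tilde\eta$, $w=v-\tilde v$ and $\pi=q-\tilde q$. The Sobolev and trace inequalities hold uniformly for $\epsilon\le1$. For $2\le j\le n$, the space $H^j(\mathcal S)$ is an algebra and a module over $H^j(\X_\epsilon)$. By (i), multiplication by $\tilde v$, $\nabla\tilde v$ or $\nabla\tilde q$ maps $H^j(\X_\epsilon)$ into $H^j(\mathcal S)$.

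\emph{Step 1: the pressure and the time derivatives.} Let $B_\eta y=(y_1,y_2,y\cdot N)$, so that $\nabla^\eta\cdot y=\nabla\cdot B_\eta y$ and $\nabla^\eta=B_\eta^{\mathsf T}\nabla$. If $\nabla g\in L^2$ and $\nabla\cdot(B_{\tilde\eta}B_{\tilde\eta}^{\mathsf T}\nabla g)=\nabla\cdot G$, then
\begin{equation}\label{Elliptic}
\|\nabla g\|_{H^j}\le C\big(\|G\|_{H^j}+\|g|_{s=0}\|_{H^{j+1}}\big),\qquad 0\le j\le n .
\end{equation}
To see this, subtract $e^sg|_{s=0}$ and test the equation against $g$. Do the same after differentiating horizontally, and then recover the derivatives in $s$ from the equation. The constant depends only on $n$ and $\Lambda$.

Taking the divergence of Euler's equation gives
\[
\nabla\cdot B_\eta\big(B_\eta^{\mathsf T}\nabla q+v\cdot\nabla^\eta v\big)=0 .
\]
The same identity holds for the approximate solution, up to the divergence of a term of size $C\varrho$. Subtracting, we see that \eqref{Elliptic} applies to $\pi$, with boundary value $\zeta$ and
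\[
\|G\|_{H^{n-1}}\le C\N\big(1+\|\nabla\pi\|_{H^{n-1}}\big).
\]
For small $\N$ this bounds $\nabla\pi$. The equations \eqref{E1} then bound $\zeta_t$ and $w_t$. Finally we differentiate the equation for $\pi$ in time and apply \eqref{Elliptic} with $j=n-2$. Altogether,
\begin{equation}\label{Lower}
\|\nabla\pi\|_{H^{n-1}}+\|\zeta_t\|_{H^{n-1}}+\|w_t\|_{H^{n-1}}+\|\nabla\pi_t\|_{H^{n-2}}\le C\N .
\end{equation}
In particular $\fa\ge1/(2\Lambda)$, and $\fa$, $\fa_t$ and $\nabla_x\fa$ are bounded.

\emph{Step 2: the energy.} For a horizontal multi-index with $|\alpha|=n$, define
\[
W_\alpha=\partial^\alpha w-v_s\,\partial^\alpha\zeta,\qquad P_\alpha=\partial^\alpha\pi-q_s\,\partial^\alpha\zeta ,
\]
and let
\[
\mathfrak E=\varrho^2+\|w\|_{L^2}^2+\|\zeta\|_{L^2}^2+\sum_{|\alpha|=n}\Big(\int_{\mathcal S}|W_\alpha|^2+\int_{\X_\epsilon}\fa\,|\partial^\alpha\zeta|^2\Big).
\]
We claim that $\mathfrak E$ is comparable to $\N^2$. The upper bound is clear, and $\mathfrak E$ controls $\|\zeta\|_{H^n}$ and the horizontal derivatives of $w$ up to order $n$. Let $\tilde N=(-\nabla_x\tilde\eta,1)$. Since $\nabla^\eta=(\nabla_x,0)+N\partial_s$, the divergence and curl equations express $\tilde N\cdot w_s$ and $\tilde N\times w_s$ through $\nabla_xw$, products of $\nabla_x\zeta$ with $v_s$, and the error in (iii). The last two are at most $C(\|\zeta\|_{H^n}+\varrho)$ in $H^{n-1}$. The claim follows by induction on the number of derivatives in $s$.

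\emph{Step 3: the equations for the good unknowns.} Let $O(\N)$ denote any function whose $L^2$ norm is at most $C\N$. Let $g$ be $v$ or $q$, and write $\dot g=g-\tilde g$. For $j=0,1,2$, with $j\ne0$ if $g=q$, we have
\[
\partial_j^\eta g-\partial_j^{\tilde\eta}\tilde g=\partial_j\dot g-(\partial_j\tilde\eta)\dot g_s-(\partial_j\zeta)\tilde g_s-(\partial_j\zeta)\dot g_s .
\]
Apply $\partial^\alpha$. The terms with $n+1$ derivatives on $\dot g$ or on $\zeta$ add up to $\partial_j^\eta\partial^\alpha\dot g-g_s\partial_j\partial^\alpha\zeta$. All other terms contain at most $n-1$ derivatives of $\partial_j\zeta$ and of $\dot g_s$, and are $O(\N)$ by (i) and \eqref{Lower}. Moreover $\partial_j^\eta g_s$ is bounded in $L^2_sL^\infty_x$. Therefore
\[
\partial^\alpha\big(\partial_j^\eta g-\partial_j^{\tilde\eta}\tilde g\big)=\partial_j^\eta\big(\partial^\alpha\dot g-g_s\partial^\alpha\zeta\big)+O(\N),
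\]
and this is also true for $j=3$. We write the difference of the convective terms as
\[
v\cdot(\nabla^\eta v-\nabla^{\tilde\eta}\tilde v)+w\cdot\nabla^{\tilde\eta}\tilde v,
\]
where the expression in parentheses is at most $C\N$ in $H^{n-1}$. With $D_t=\partial_0^\eta+v\cdot\nabla^\eta$, we obtain
\begin{equation}\label{Good1}
D_tW_\alpha+\nabla^\eta P_\alpha=O(\N),\qquad \nabla^\eta\cdot W_\alpha=O(\N),\qquad P_\alpha=O(\N)\qquad\text{in }\mathcal S .
\end{equation}
On $s=0$ we have $\pi=\zeta$, and the trace of $w$ is at most $C\N$ in $H^{n-1}$. Differentiating the boundary conditions in the same way gives
\begin{equation}\label{Good2}
P_\alpha=\fa\,\partial^\alpha\zeta,\qquad W_\alpha\cdot N=(\partial_t+v_1\partial_1+v_2\partial_2)\partial^\alpha\zeta+O(\N).
\end{equation}

\emph{Step 4: the energy inequality.} The spatial part of $D_t$ is a divergence free vector field on $\mathcal S$, tangent to the boundary. Hence \eqref{Good1} and \eqref{Good2} give, up to terms bounded by $C\N^2$,
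\[
\frac12\frac d{dt}\int_{\mathcal S}|W_\alpha|^2\simeq-\int_{s=0}P_\alpha\,W_\alpha\cdot N\simeq-\frac12\frac d{dt}\int_{\X_\epsilon}\fa\,|\partial^\alpha\zeta|^2 .
\]
The $L^2$ terms in $\mathfrak E$ are controlled directly by \eqref{Lower}. Thus $|d\mathfrak E/dt|\le C\mathfrak E$, and Gr\"onwall's inequality completes the proof.
\end{proof}

\section{Justification of Whitham's Equations}

We use the classical local theory in the following form. The references treat $\R^2$, and their proofs apply equally to periodic data. We use it only for fixed $\epsilon$.

\begin{theorem}[\cite{Wu,ABZ,WZ}]\label{Local}
For $(\eta_0,\psi_0)\in H^\infty(\X_\epsilon)$, the system \eqref{WW} has a unique solution with $(\eta,\psi)$ smooth in time with values in $H^\infty$, on a maximal open interval containing $0$. If an endpoint of this interval is finite, then $\|\eta\|_{H^n}+\|v\|_{H^n(\mathcal S)}+\sup\fa^{-1}$ is unbounded near it.
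\end{theorem}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $\bu=(U^1,p_T,\Psi)$ be given by Proposition \ref{Approx}, and put $S^\epsilon=S_0-\int_0^T\omega^\circ(p)$. Define $(\eta_a,\phi_a)$ by \eqref{Ansatz} and \eqref{Profiles}, with phase $S^\epsilon/\epsilon$. For wave trains these functions are periodic, because $S^\epsilon-S_0$ is. Proposition \ref{Approx} and the definition of $\mathcal Y_r$ give
\begin{equation}\label{Close}
\|p-p^0\|_{1/2}+\|S^\epsilon-S\|_{1/2}+\||D|(\Psi-\Psi^0)\|_{1/2}\le C\epsilon,\qquad \|U^1\|_{1/2}+\|\Psi\|_{1/2}\le C .
\end{equation}
For real $|T|\le T_0/4$, Lemma \ref{Algebra}(c) gives the same bounds for each derivative in $(X,T)$. In particular the term $\epsilon\Psi_T$ in \eqref{Profiles} is $O(\epsilon)$.

\emph{The residual.} The difference $\nabla_XS^\epsilon-k$ is minus the time integral of the second component of $\F(\bu)$. So the residuals of $(\eta_a,\phi_a)$, as functions of $(\theta,s,X,T)$, are $O(2^{-1/(4K\epsilon)})$ in $\A_{1/3}(\mathbf F)$. The spaces $\mathbf E$ and $\mathbf F$ embed in $L^2$-based Sobolev spaces of $(\theta,s)$. Plancherel's theorem in $X$ and Sobolev's inequality in $\theta$ therefore convert this bound into one in $H^{n+2}$ of the variables $(x,s)$, at the cost of a factor $C\epsilon^{-1}$. The same holds for time derivatives, up to total order $n+2$. With $\gamma=1/(20K)$, all of these norms are $o(e^{-3\gamma/\epsilon})$. This proves (a).

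\emph{The hypotheses of Proposition \ref{Stability}.} In the coordinates $s=z-\eta_a$, define
\[
\tilde\eta=\eta_a,\qquad \tilde v=v_a-e_3\int_{-\infty}^sR_0\,ds',\qquad \tilde q=-\partial_t\phi_a-\tfrac12|v_a|^2+e^sR_2,
\]
where $\partial_t\phi_a$ is the derivative at fixed $z$. Then \eqref{E2} holds exactly. Without the corrections involving $R_0$ and $R_2$, the two interior equations in \eqref{E1} would hold identically. So (iii) holds with $\varrho=e^{-3\gamma/\epsilon}$.

For (i), the contributions of $\varphi$ and of the corrections are $O(e^{\nu s})$. By \eqref{Close}, the contribution of $\Phi$ to each derivative of $\tilde v$ or $\nabla\tilde q$ is bounded by
\[
C\int\epsilon|\xi|\,e^{\epsilon s|\xi|}g(\xi)\,d\xi,
\]
where $(1+|\xi|)g$ is bounded in $L^1$. This function of $s$ is bounded in $L^\infty$, and also in $L^2$, because $\|\epsilon|\xi|e^{\epsilon s|\xi|}\|_{L^2_s}=(\epsilon|\xi|/2)^{1/2}$. Square integrability in $(x,s)$ follows from the same identity and Plancherel's theorem. Finally, on $s=0$ the quantity $1-\tilde q_s$ differs by $O(\epsilon)$ from the Taylor coefficient of the wave $U^\circ(p)$, and $p$ stays in a compact subset of $\mathcal P$. Hence (i) and (ii) hold with $\Lambda$ independent of $\epsilon$.

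\emph{Long-time existence.} Let $(\eta_0,\psi_0)$ be as in (b). We apply \eqref{Elliptic} with $j=n$ to the difference of the two initial potentials in the flattened coordinates, writing $R_0=\partial_s\int_{-\infty}^sR_0$. This gives $\N(0)\le Ce^{-3\gamma/\epsilon}$. Put $\mathscr T=\min(T_0/4,\gamma/C_1)$. For $|t|\le\mathscr T\epsilon^{-1}$, and for as long as the solution exists with $\N\le1/C_1$, Proposition \ref{Stability} gives
\[
\N(t)\le Ce^{-2\gamma/\epsilon},\qquad \fa\ge1/(2\Lambda).
\]
For small $\epsilon$ this improves the assumed bound on $\N$. By continuity and Theorem \ref{Local}, the solution exists and obeys these estimates on the whole interval. Since $\tilde v-v_a$ is $O(e^{-3\gamma/\epsilon})$ in $H^n$, this proves (b).

\emph{The asymptotics.} Put $Z^\epsilon=Z^0e^{i(S^\epsilon-S)/\epsilon}$. Then $|Z^\epsilon|^2=A$ and $Z^\epsilon|_{T=0}=Z_0$, and the derivatives of $Z^\epsilon$ are bounded by \eqref{Close}. By \eqref{Family},
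\[
H^\circ(S^\epsilon/\epsilon;p^0)=H^\circ(S/\epsilon;\nabla S,Z^\epsilon),
\]
and similarly for $v^\circ$. By \eqref{Profiles} and \eqref{Close}, $\eta_a$ differs from this function by $O(\epsilon)$. The velocity due to $\varphi$ differs from $v^\circ$ by $O(\epsilon e^{\nu s})$. The velocity due to $\Phi$ differs from $\nabla_{x,z}(e^{\epsilon z|D|}\Psi^0)$ by $O(\epsilon^2)$. Part (c) now follows from (b) and Sobolev's inequality.
\end{proof}

\appendix

\section{Nondegeneracy along the Stokes Branch}

Here we prove Proposition \ref{Branch}. Let $h$ be smooth and periodic, and map the lower half plane conformally onto the region below its graph. We normalize the map so that its boundary values are
\[
\sz(\alpha)=\alpha+\mathcal Hw+iw,\qquad w=h(\Re\sz),
\]
where $\mathcal H$ is the periodic Hilbert transform and $(\mathcal Hw)'=|D|w$. The function $w$ depends smoothly on $h$ along smooth curves. For speed $c$, the potential that solves the first two steady equations has trace $c\,\mathcal Hw$, up to a constant. Its Bernoulli residual is $-\mathsf B/(2|\sz'|^2)$ and its impulse is $\mathsf I$, where
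\[
\mathsf B(w,c)=(c^2-2w)\big((1+|D|w)^2+w'^2\big)-c^2,\qquad \mathsf I(w,c)=c\av{w|D|w}.
\]

We use the following result of Buffoni, Dancer and Toland \cite{BDT}, \cite[Chapters 9--11]{BT}. There is a continuous path $(w_\tau,c_\tau)$, $\tau\ge0$, of even solutions of $\mathsf B=0$ with these properties.
\begin{itemize}
\item It starts at $(0,1)$ along the local bifurcation curve, and has a real analytic reparametrization near each of its points.
\item For $\tau>0$ the function $w_\tau$ is smooth, $c^2-2w>0$ and $1+|D|w>0$, and $w'<0$ on $(0,\pi)$.
\item The infimum of $c^2-2\max w$ along the path is zero.
\end{itemize}
This path is the Stokes branch. We regard it as lying in $H^2\times\R$; by elliptic regularity the choice of Sobolev space is immaterial.

Let $(\dot h,\dot f,\dot c)$ solve the linearized steady equations at one of these waves, with $\dot I=0$. By reflection symmetry we may treat separately the case of even $\dot h$, and the case of odd $\dot h$ with $\dot c=0$. The curve $(h,f,c)+\lambda(\dot h,\dot f,\dot c)$ solves the steady equations up to $O(\lambda^2)$. By Schauder estimates for the Neumann problem, its velocity differs by $O(\lambda^2)$ from that of the potential described above. Hence the corresponding variation $\dot w$ satisfies
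\begin{equation}\label{Lin}
D\mathsf B(\dot w,\dot c)=0,\qquad D\mathsf I(\dot w,\dot c)=0 .
\end{equation}
Differentiating $w=h(\Re\sz)$ also gives
\begin{equation}\label{Normal}
y:=\Im(\dot\sz/\sz')=\dot h(\Re\sz)\,\Re\sz'/|\sz'|^2 .
\end{equation}
If $\dot h=0$ and $\dot c=0$, then $\dot f$ is a decaying harmonic function with zero Neumann data, and so it vanishes.

\emph{Odd perturbations.} We use Plotnikov's transformation \cite{Pl}. The first equation of \eqref{Lin} reads $\Re(\dot\sz'/\sz')=\dot w/(c^2-2w)$. Write $\dot\sz=\sz'(y_1+iy)$. The second factor is the boundary value of a bounded holomorphic function, so $y_1'=|D|y$. Differentiating $\mathsf B=0$ gives $\Re(\sz''/\sz')=w'/(c^2-2w)$. The terms containing $y_1$ itself therefore cancel, and
\[
|D|y=Vy,\qquad V=\Im\frac{\sz''}{\sz'}+\frac{\Re\sz'}{c^2-2w}.
\]
Here $V$ is smooth and even, and $y$ is odd. Translation gives the solution $y_0=-w'/|\sz'|^2$, which is positive on $(0,\pi)$.

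On odd functions, identified with $L^2(0,\pi)$, the operator $e^{-t|D|}$ has a positive kernel, because the Poisson kernel is even and decreasing on $(0,\pi)$. By the Perron--Frobenius theorem, the lowest eigenvalue of $|D|-V$ on this space is simple and has a positive eigenfunction. That eigenfunction cannot be orthogonal to $y_0$, so the lowest eigenvalue is $0$. Thus $y$ is a multiple of $y_0$, and by \eqref{Normal} the perturbation is a translation.

\emph{Even perturbations.} Consider the operator
\[
\mathsf T_\tau=(D\mathsf B,D\mathsf I):H^2_{\rm even}\times\R\to H^1_{\rm even}\times\R
\]
at $(w_\tau,c_\tau)$. The principal part of $D\mathsf B$ is a positive multiple of $(1+|D|w)|D|+w'\partial_\alpha$. This is homotopic through elliptic operators to $(1+|D|w)|D|$, so $\mathsf T_\tau$ is Fredholm of index $0$. By \eqref{Lin}, \eqref{Normal} and the odd case, the wave is nondegenerate whenever $\mathsf T_\tau$ is invertible.

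Near the flat state, the branch consists of the solutions $w=a(\cos\alpha+\tilde w)$ of $a^{-1}\mathsf B=0$, with $\tilde w$ orthogonal to $\cos\alpha$. Since $D_w\mathsf B(0,c)=2(c^2|D|-1)$, the derivative of $a^{-1}\mathsf B$ in $(\tilde w,c)$ is invertible for small $a$. For small $a>0$ the kernel of $D\mathsf B$ is therefore the tangent line of the branch. On the branch $\mathsf I=a^2/2+O(a^3)$ is analytic in $a$, so $D\mathsf I$ does not vanish on this line. Thus $\mathsf T_\tau$ is invertible for small $\tau>0$, and these waves form a regular family together with the flat state.

Near any point of the path, $\mathsf T_\tau$ is an analytic family of Fredholm operators of index $0$ in the local parameter. By the analytic Fredholm theorem it is either nowhere invertible near that point, or invertible except at isolated points. These two alternatives define disjoint open subsets of $(0,\infty)$, and the second is not empty. So the second holds everywhere, which proves the first assertion of Proposition \ref{Branch}.

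Finally, at a nondegenerate wave the system \eqref{IFT}, with $k=(1,0)$ and $Z>0$, gives a unique local curve of solutions parametrized by $I=Z^2$. By uniqueness they have the symmetry of Stokes waves, and they are smooth by Lewy's theorem \cite{Lw}. They are nondegenerate because the linearization of \eqref{IFT} remains invertible. Since $m$ can be taken arbitrarily large, they form a regular family. By local uniqueness, the family that contains the flat state can be continued in this way along the branch until a degenerate wave is reached. \qed

\end{document}
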